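\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\TT{\mathcal T}
\def\LL{\mathcal L}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{Complex structures on six-dimensional GKM manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrability problem for $6$-dimensional GKM manifolds. To each cyclic periodic triangulation of the plane we attach a GKM graph, and we construct a simply connected compact complex threefold with a holomorphic $\C^*$-action whose cohomology, Chern classes and weights are those of the graph. We deduce that the almost complex structure of every simply connected $6$-dimensional GKM manifold with $4$ fixed points is homotopic to a complex structure. The four types that are not projective give
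\begin{enumerate}
\item[(P2)] a complex structure on $\C P^3$ with $c_1=-2x$,
\item[(P3)] a complex structure on $\C P^3$ with $c_1=0$,
\item[(Q2)] a complex structure on the quadric $Q_3$ with $c_1=-x$,
\item[(S)] a complex structure on $S^2\times S^4$.
\end{enumerate}
We also show that every connected sum of copies of $S^2\times S^4$ and $\C P^3$ is a complex manifold, and that a holomorphic vector field on a compact complex threefold can have exactly two zeros, both simple.
\end{abstract}

\maketitle

\section{Introduction}

A \textbf{GKM manifold} is a compact connected almost complex manifold $(M,J)$ without odd cohomology on which a torus $T$ acts, preserving $J$, with finitely many fixed points and pairwise linearly independent weights at each of them. The fixed points and the invariant $2$-spheres form a labeled graph, the GKM graph of $M$. Throughout, $\dim M=6$, the torus $T=T^2$ acts effectively, and coefficients are in $\Z$ unless we specify others.

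Jang \cite{J} determined the possible weights of circle actions with $4$ fixed points on almost complex $6$-manifolds. Building on this, Jang, Kuroki, Masuda and Sato \cite{JKMS} showed that a GKM manifold with $4$ fixed points has one of six graphs. Types (P1) and (Q1) are realized by the projective varieties $\C P^3$ and $Q_3$. Types (P2), (P3), (Q2) and (S) are realized in \cite{JKMS} by almost complex structures of Todd genus zero on $\C P^3$, $\C P^3$, $Q_3$ and $S^2\times S^4$, respectively.

Can the last four be deformed to complex structures? The question contains a classical problem: Calabi \cite{Ca} showed that the octonionic structure on $S^2\times S^4$ is not integrable, leaving open whether this manifold is complex. There is a related problem about two fixed points. Kosniowski \cite{Ko} proved that a compact complex manifold with a holomorphic vector field having exactly two zeros, both simple, has complex dimension $1$ or $3$. His theorem does not decide whether dimension $3$ occurs.

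In 2026, Alp\"oge \cite{Al} announced a complex structure on $S^6$, obtained by compactifying a family of non-algebraic $2$-tori over $\C P^1$, and Engel \cite{En} described it in terms of a rational elliptic surface. In this paper, we develop that idea into a construction that realizes a prescribed GKM graph from an infinite family, the graphs of cyclic periodic triangulations (Section~\ref{sec:graph}). Every positive even number of vertices occurs in this family.

\begin{theorem}\label{thm:int}
Let $(M,J)$ be a simply connected $6$-dimensional GKM manifold. Suppose that either
\begin{enumerate}
\item[(a)] the GKM graph of $M$ is the graph of a cyclic periodic triangulation, or
\item[(b)] $M$ has $4$ fixed points.
\end{enumerate}
Then $J$ is homotopic to an integrable almost complex structure.
\end{theorem}

\begin{theorem}\label{thm:ex}
The following hold.
\begin{enumerate}
\item Every connected sum of copies of $S^2\times S^4$ and $\C P^3$ admits a complex structure.
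\item The smooth manifold $\C P^3$ admits a complex structure with $c_1=0$.
\item For all coprime integers $a,b$ with $ab(a+b)\ne0$, there is a complex structure on $S^6$ with a holomorphic $\C^*$-action that has exactly two fixed points, with weights $\{a,b,-a-b\}$ and $\{-a,-b,a+b\}$.
\end{enumerate}
\end{theorem}

The paper is arranged as follows.
\begin{itemize}
\item In Section~\ref{sec:graph}, we define the graphs, state the main existence theorem (Theorem~\ref{thm:main}), and deduce Theorem~\ref{thm:int}(a).
\item In Section~\ref{sec:con}, we construct the threefolds. In Section~\ref{sec:coh}, we compute their cohomology and Chern classes.
\item In Sections~\ref{sec:p2}--\ref{sec:s}, we treat the types of \cite{JKMS} in turn, which proves Theorem~\ref{thm:int}(b) and Theorem~\ref{thm:ex}.
\item In Appendix~\ref{sec:app}, we prove the version of Mumford's toric degeneration that we need.
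\end{itemize}

\begin{remark}
We comment on sources and scope.
\begin{enumerate}
\item The existence of a complex structure on $S^6$ is not claimed as new, nor are the complex structures on $\C P^3$ and $Q_3$ that follow from it by blowing up. We also owe the overall plan to \cite{Al,En}: divide a $\C^*$-bundle over an elliptic surface by a lifted translation, insert a toric fiber as in \cite{Mu}, and kill the fundamental group by regluing. We cite these two preprints from memory and use no result from them. Our version starts from a surface with only semistable fibers, needs no multiple fibers, and lets us prescribe the toric fiber and the weights. Individual cases, $S^2\times S^4$ in particular, may have been obtained independently since \cite{Al}.
\item Our threefolds map onto $\C P^1$. Hence Theorem~\ref{thm:ex}(3), like \cite{Al}, rests on examples that contradict the assertion of \cite{CDP} that a complex structure on $S^6$ has algebraic dimension zero. We therefore give the construction and the homology computation in full.
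\item Our complex structures carry holomorphic actions of $\C^*$. We do not claim that they are invariant under $T$.
\end{enumerate}
\end{remark}

\section{GKM graphs of periodic triangulations}\label{sec:graph}

Let $L\subset\Z^2$ be a subgroup of finite index $d$. A \textbf{periodic triangulation} is an $L$-invariant triangulation $\TT$ of $\R^2$ by lattice triangles of area $1/2$. Its vertex set is $\Z^2$, and it has $2d$ triangles modulo $L$. We call it \textbf{cyclic} if $\Z^2/L$ is cyclic.

For a triangle $\sigma$ and a vertex $v$ of $\sigma$, let $b_{\sigma,v}$ be the affine function that is $1$ at $v$ and $0$ at the other two vertices. With $T=\R^2/\Z^2$, its linear part $\nabla b_{\sigma,v}$ is a primitive element of $\Hom(\Z^2,\Z)=H^2(BT)$. We define a GKM graph $\Gamma_\TT$ as follows.
\begin{enumerate}
\item Its vertices are the triangles of $\TT$ modulo $L$, and its edges are dual to the edges of $\TT$ modulo $L$.
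\item The edge leaving $\sigma$ through the side opposite to $v$ has label $\nabla b_{\sigma,v}$.
\end{enumerate}

A primitive vector $\nu\in\Z^2$ is \textbf{admissible} if it generates $\Z^2/L$ and is parallel to no edge of $\TT$. A cyclic periodic triangulation has admissible vectors: in a basis with $L=\Z\times d\Z$, take $\nu=(m,1)$ with $m$ large. For admissible $\nu$, put
\[
w_{\sigma,v}=\nabla b_{\sigma,v}(\nu),\qquad e_\sigma=\prod_{v\in\sigma}w_{\sigma,v}.
\]
For each $\sigma$, the three integers $w_{\sigma,v}$ are non-zero and have sum zero.

For a function $\phi\colon\Z^2/L\to\Q$, put $\phi_\sigma=\sum_{v\in\sigma}\phi(v)w_{\sigma,v}$. We call $\phi$ \textbf{integral} if its reduction modulo $\Z$ is the sum of a constant and a homomorphism $\Z^2/L\to\Q/\Z$. Let $H_L$ be the group of integral functions modulo constants.

\begin{theorem}\label{thm:main}
Let $\TT$ be a cyclic periodic triangulation and let $\nu$ be admissible. There is a compact complex threefold $X=X(\TT,L,\nu)$ with a holomorphic $\C^*$-action such that the following hold.
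\begin{enumerate}
\item The fixed points correspond to the triangles $\sigma$ of $\TT$ modulo $L$, and the weights at $\sigma$ are the $w_{\sigma,v}$.
\item $X$ is simply connected, $H^{\mathrm{odd}}(X)=0$, $b_2(X)=d-1$ and $c_1(X)=0$.
\item There is an isomorphism $H_L\to H^2(X)$, $\phi\mapsto x_\phi$, with
\begin{equation}\label{eq:forms}
\int_Xx_\phi^3=\sum_\sigma\frac{\phi_\sigma^3}{e_\sigma},\qquad
\int_Xp_1x_\phi=\sum_\sigma\frac{\phi_\sigma\sum_{v\in\sigma}w_{\sigma,v}^2}{e_\sigma},
\end{equation}
where $\sigma$ runs over the triangles modulo $L$.
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{sec:con} and~\ref{sec:coh}. To apply the theorem, we recall the following classification. By Poincar\'e duality, a closed oriented $6$-manifold without odd cohomology has torsion-free cohomology.

\begin{theorem}[Wall \cite{Wa}, Jupp \cite{Ju}]\label{thm:wall}
Let $M,M'$ be closed oriented simply connected smooth $6$-manifolds without odd cohomology. An isomorphism $H^2(M')\to H^2(M)$ that preserves the cubic form, the linear form given by $p_1$, and $w_2$ is induced by an orientation preserving diffeomorphism. Two almost complex structures on $M$ inducing the given orientation are homotopic if they have the same $c_1$.
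\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:int}(a), assuming Theorem~\ref{thm:main}]
Let $M$ have GKM graph $\Gamma_\TT$. Restriction to $M^T$ embeds $H^2_T(M)$ in the graph cohomology $H^2_T(\Gamma_\TT)$, with finite cokernel by \cite{GKM}. We claim that the cokernel is zero. For a prime $p$, the module $H^*_T(M;\Z/p)$ is free of rank $|M^T|$ over $H^*(BT;\Z/p)$. The Thom class of a fixed point restricts there to the product of the weights, which is non-zero modulo $p$, and it restricts to zero at the other fixed points. So restriction to $M^T$ has full rank modulo $p$, and is therefore injective modulo $p$. This proves the claim.

An element of $H^2_T(\Gamma_\TT)$ is the gradient of a continuous function $\Phi$ on $\R^2$ that is affine on each triangle, takes integer values on $\Z^2$, and has $L$-periodic gradient. There is a unique rational linear function $\ell$ such that $\phi=\Phi-\ell$ is $L$-periodic, and $\phi$ is integral. Up to a constant, every integral function arises in this way. Hence
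\[
H^2(M)=H^2_T(\Gamma_\TT)/H^2(BT)\cong H_L.
\]
Choose an admissible $\nu$. The localization theorem \cite{AB} for the corresponding subcircle shows that \eqref{eq:forms} holds on $M$. Moreover, $c_1(M)=0$, since the weights at each fixed point have sum zero. Theorem~\ref{thm:wall} now gives a diffeomorphism $M\to X(\TT,L,\nu)$, and the pullback of the complex structure is homotopic to $J$.
\end{proof}

For Theorem~\ref{thm:int}(b), we use the following result.

\begin{theorem}[{\cite[Theorem 2.5 and Sections 3--8]{JKMS}}]\label{thm:types}
Let $M$ be a $6$-dimensional GKM manifold with $4$ fixed points. Then $H^2(M)$ has a generator $x$ for which the invariants of $M$ are given by one of the columns below.
\[
\begin{array}{c|cccccc}
&\mathrm{(P1)}&\mathrm{(P2)}&\mathrm{(P3)}&\mathrm{(Q1)}&\mathrm{(Q2)}&\mathrm{(S)}\\ \hline
\int x^3&1&1&1&2&2&0\\
\int p_1x&4&4&4&2&2&0\\
c_1&4x&-2x&0&3x&-x&0
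\end{array}
\]
\end{theorem}

By Theorem~\ref{thm:wall}, it suffices to realize each column by a simply connected compact complex threefold without odd cohomology. The varieties $\C P^3$ and $Q_3$ do this for (P1) and (Q1). We realize the other columns in Sections~\ref{sec:p2}--\ref{sec:s}.

\section{Construction}\label{sec:con}

Since $L+\Z\nu=\Z^2$, some element of $L$ completes $\nu$ to a basis of $\Z^2$. In this section and the next, we use this basis, so that
\[
L=\Z\times d\Z,\qquad \nu=(0,1).
\]

\subsection{An elliptic surface}

Let $Y\to\C P^1$ be the relatively minimal rational elliptic surface defined by
\begin{equation}\label{eq:Y}
y^2+txy+y=x^3+x^2,\qquad t\in\C .
\end{equation}
Let $O$ be the zero section and $P$ the section $(0,0)$. The discriminant is
\[
-(t^4-t^3+8t^2-36t+43).
\]
It is irreducible modulo $2$, so it has four simple roots. Thus the part $U$ of $Y$ over $\C$ has four singular fibers, all irreducible with one node.

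With $s=1/t$, $x'=s^2x$ and $y'=s^3y$, the equation becomes
\[
y'^2+x'y'+s^3y'=x'^3+s^2x'^2 .
\]
This cubic is nodal at $s=0$, and its discriminant vanishes there to order $8$. So the fiber $Y_\infty=Y\setminus U$ is a cycle of rational curves $\Theta_0,\dots,\Theta_7$, where $\Theta_0$ meets $O$. The section $P$ passes through the node, and $2y'+x'+s^3$ vanishes to order $3$ along $P$. Hence $P$ meets $\Theta_{\pm3}$ \cite[Lemma 5.1]{Si}, and we number the cycle so that it meets $\Theta_3$. In particular, $P$ and $O$ are disjoint.

We use the Tate uniformization near $s=0$, see \cite{Kod}. It consists of a holomorphic function $q(s)$ with a zero of order $8$ and a local biholomorphism $(z,s)\mapsto Y$, defined for $z\in\C^*$ and small $s$. It identifies the fiber over $s\neq0$ with the group $\C^*/q^{\Z}$, and it identifies $\C^*\times\{0\}$ with $\Theta_0$ minus its two nodes. After inverting $z$ if necessary, $P$ is given by $z=p(s)$, where $p$ has a zero of order $3$.

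\subsection{A family of tori}

Let $\tau\colon U\to U$ be the translation by $P$. Let $\LL_1=\mathcal O_U(P-O)$, and let $\mathbf 1$ be its meromorphic section with divisor $(P)-(O)$. The divisor of $\mathbf 1\circ\tau$ is $(O)-(-P)$. By \eqref{eq:Y}, the divisor of the function $x$ on $U$ is $(P)+(-P)-2(O)$. Therefore, the rule
\[
\tilde\tau(\mathbf 1(u))=x(u)\,\mathbf 1(\tau u)\qquad(u\in U)
\]
defines an automorphism $\tilde\tau$ of the line bundle $\LL_1$ covering $\tau$.

\begin{lemma}\label{lem:tate}
For small $s\ne0$, the bundle $\LL_1$ is the quotient of $\{(z,w)\in\C^*\times\C\}$ by $(z,w)\mapsto(qz,pw)$, and
\[
\tilde\tau(z,w)=(pz,rw),
\]
where $r=r(s)$ is holomorphic with a simple zero at $s=0$.
\end{lemma}

\begin{proof}
The function $\vartheta(z)=(1-z)\prod_{n\ge1}(1-q^nz)(1-q^n/z)$ satisfies $\vartheta(qz)=-z^{-1}\vartheta(z)$. So $g(z)=\vartheta(z/p)/\vartheta(z)$ satisfies $g(qz)=p\,g(z)$. Thus $g$ is a meromorphic section of the stated quotient with divisor $(P)-(O)$, and we identify it with $\mathbf 1$. Then $\tilde\tau$ multiplies $w$ by
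\[
r=x\,\frac{g(pz)}{g(z)}=x\,\frac{\vartheta(z)^2}{\vartheta(pz)\,\vartheta(z/p)} .
\]
On each fiber this is an elliptic function without zeros or poles, so it depends only on $s$. Fix a generic $z$. As functions of $s$, the factors $x=s^{-2}x'$, $\vartheta(z)$, $\vartheta(pz)$ and $\vartheta(z/p)$ are meromorphic at $0$, of orders $-2$, $0$, $0$ and $-3$. Hence $r$ has order $1$.
\end{proof}

Let $\LL^\times$ be the complement of the zero section in $\LL=\LL_1^{\otimes d}$. For a real number $R\ge1$, let $h=R\,\tilde\tau^{\otimes d}$, and put
\[
X^\circ=\LL^\times/\langle h\rangle .
\]
By Lemma~\ref{lem:tate}, the fiber of $X^\circ$ over a small $s\neq0$ is
\begin{equation}\label{eq:gamma}
(\C^*)^2/\langle\gamma_1,\gamma_2\rangle,\qquad \gamma_1=(q,p^d),\quad \gamma_2=(p,Rr^d).
\end{equation}
Since $8\cdot1-3^2<0$, we can fix $s_0>0$ such that, for $0<|s|\le2s_0$, this description is valid, $|q|<1$, and
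\begin{equation}\label{eq:det}
\log|q|\log|r|-(\log|p|)^2<0 .
\end{equation}
Let $\Delta=\{|s|\le s_0\}$ and $D=\{|t|\le1/s_0\}$. These are complementary closed discs in $\C P^1$.

\begin{lemma}\label{lem:open}
For large $R$, the group $\langle h\rangle\cong\Z$ acts freely and properly discontinuously on $\LL^\times$, and $X^\circ\to\C$ is proper.
\end{lemma}

\begin{proof}
The assertions are local over $\C$. For $0<|s|<2s_0$, the determinant of the vectors $\log|\gamma_1|,\log|\gamma_2|\in\R^2$ is
\[
d\big(\log|q|\log|r|-(\log|p|)^2\big)+\log|q|\log R .
\]
It is negative for every $R\ge1$ by \eqref{eq:det}. So these vectors span a lattice that depends continuously on $s$, and the assertions hold over this region.

Over the compact disc $D$, choose a Hermitian metric on $\LL$. For large $R$ there is a constant $C$ with $2\|\xi\|\le\|h\xi\|\le C\|\xi\|$ for all $\xi\in\LL$ over $D$. Hence the action is free and properly discontinuous there, and every orbit meets the compact set $\{1\le\|\xi\|\le C\}$.
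\end{proof}

We fix such an $R$. Then $X^\circ$ is a complex threefold. Scalar multiplication in $\LL$ induces a holomorphic $\C^*$-action on it, whose generating vector field vanishes nowhere.

\subsection{The fiber at infinity}

Let $V$ be the toric threefold whose fan consists of the cones over the faces of $\TT\times\{1\}\subset\R^3$, and let $(z,w,s)$ be the coordinates of its open orbit. Each triangle $\sigma$ gives a chart $\C^3$, whose coordinates $z_{\sigma,v}$ are the characters corresponding to the affine functions $b_{\sigma,v}$. Their product is $s$. In particular, $V$ is smooth, and $\{s=0\}$ is a reduced divisor with one component for each $v\in\Z^2$.

The orders of $\gamma_1$ and $\gamma_2$ at $s=0$ are $(8,3d)$ and $(3,d)$. These vectors form a basis of $L=\Z\times d\Z$. By Lemma~\ref{lem:mumford}, for small $\eta\in(0,s_0)$ the action of $\langle\gamma_1,\gamma_2\rangle$ extends to a free and properly discontinuous action on $V_\eta=\{|s|<\eta\}\subset V$, and the quotient is proper over $\{|s|<\eta\}$.

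We glue this quotient to $X^\circ$ by \eqref{eq:gamma} and obtain a compact complex threefold $X_0\to\C P^1$. Its fiber over $s=0$ is
\[
W=\bigcup_{v\in\Z^2/L}W_v ,
\]
where the $W_v$ are $d$ distinct irreducible surfaces.

\subsection{Regluing}

Choose a point $c$ with $\eta<|c|<s_0$, a small disc $\Delta_c$ around it, and a branch of $\log\gamma_2(s)\in\C^2$ on $\Delta_c$. The expression
\[
\kappa(s)=\exp\Big(\frac{\log(s-c)}{2\pi i}\log\gamma_2(s)\Big)\in(\C^*)^2
\]
is well defined up to powers of $\gamma_2(s)$. So translation by $\kappa$ is a fiber preserving biholomorphism of the part of $X_0$ over $\Delta_c\setminus\{c\}$. We remove the fiber over $c$ from $X_0$ and glue in the part over $\Delta_c$ by this biholomorphism. The result is a compact complex threefold
\[
X\to\C P^1 .
\]
It agrees with $X_0$ away from the fiber over $c$, and it is a proper submersion over $\Delta\setminus\{0\}$. We write $X_D$ and $X_\Delta$ for the parts over $D$ and $\Delta$.

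Multiplication by constants in $(z,w)$ commutes with $\gamma_1$, $\gamma_2$ and $\kappa$. Hence $(\C^*)^2$ acts on $X_\Delta$. Its second factor agrees with the $\C^*$-action on $X^\circ$, so it acts holomorphically on all of $X$. It acts on the coordinate $z_{\sigma,v}$ with weight $w_{\sigma,v}\ne0$. Therefore its fixed points are the origins of the charts, which proves Theorem~\ref{thm:main}(1).

\section{Cohomology and Chern classes}\label{sec:coh}

\subsection{The open elliptic surface}

Let $E\subset U$ be a smooth fiber over a point of $\partial D$, and let $\rho\subset U$ be the torus $\{|z|=1,\ |s|=s_0\}$.

\begin{lemma}\label{lem:U}
The following hold.
\begin{enumerate}
\item $U$ is simply connected.
\item $H_2(U)$ has a basis $E,\rho,\theta$, on which $c_1(\LL_1)$ takes the values $0,0,1$.
\item $\tau_*$ is the identity on $H_2(U,E)$, and $(\tau_*-1)H_2(U)=\Z E$.
\end{enumerate}
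\end{lemma}

\begin{proof}
The surface $Y$ is simply connected, and $H_2(Y)$ is unimodular of rank $10$. The classes $O,\Theta_0,\dots,\Theta_7$ span a sublattice of rank $9$ and discriminant $\pm8$. By the height formula \cite[Theorem 8.6]{Sh}, the component of $P$ orthogonal to this sublattice has square
\[
-\Big(2-\frac{3\cdot5}{8}\Big)=-\frac18 .
\]
So $O,P,\Theta_0,\dots,\Theta_7$ have discriminant $\pm1$ and form a basis of $H_2(Y)$.

By duality, $H_k(Y,U)\cong H^{4-k}(Y_\infty)$, and we have an exact sequence
\[
0\to H^1(Y_\infty)\to H_2(U)\to H_2(Y)\to\Z^8\to H_1(U)\to0 .
\]
The map to $\Z^8$ is given by intersection with the $\Theta_i$. It is surjective, since the $\Theta_i$ are part of a basis of a unimodular lattice. Hence $H_1(U)=0$. Up to homotopy, $U$ is obtained from $E$ by attaching four Lefschetz thimbles, so $\pi_1(U)$ is abelian. This proves (1).

The solid torus $\{|z|=1,\ |s|\le s_0\}$ meets a loop around the cycle $Y_\infty$ once, so it generates $H_3(Y,U)\cong H^1(Y_\infty)\cong\Z$. Thus $\rho$ generates the kernel of $H_2(U)\to H_2(Y)$. The image of this map is the orthogonal complement of the $\Theta_i$, and intersection with $(O,P)$ identifies it with $\Z^2$. The class $E$ corresponds to $(1,1)$. Let $\theta\in H_2(U)$ correspond to $(0,1)$. This proves (2).

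The group $H_2(U,E)$ is the direct sum of four groups $H_2(U_i,E)\cong\Z$, where $U_i$ is the part of $U$ over a thin disc joining the base point to the $i$-th critical value. Each summand injects into $H_1(E)$, because the vanishing cycles are non-zero. The map $\tau$ preserves $U_i$ and acts trivially on $H_1(E)$. So it acts trivially on $H_2(U,E)$, and $(\tau_*-1)H_2(U)\subset\Z E$. Finally, $\tau(O)=P$ gives $\tau_*\theta\cdot P=\theta\cdot O=0$. Therefore $\tau_*\theta=\theta-E$, which proves (3).
\end{proof}

\subsection{The open threefold}

Let $F\subset X^\circ$ be the fiber over the same point as $E$. We use the following cycles, all of which lie in $X_D\cap X_\Delta$.
\begin{enumerate}
\item $\delta\subset F$ is an orbit of the unit circle of the $\C^*$-action.
\item $\lambda\subset F$ is the image of the path $\exp(u\log\gamma_2)$, $0\le u\le1$. Here the branch of $\log\gamma_2$ is continued from $\Delta_c$.
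\item $\mu$ is the loop $\{z=w=1,\ |s|=s_0\}$.
\item $\tilde\rho$ is the torus $\{|z|=1,\ w=1,\ |s|=s_0\}$.
\end{enumerate}
A circle action on a space defines a homomorphism $H_1\to H_2$, which sends a loop to the torus that it sweeps out. Let $\delta\times\lambda$ be the torus swept out by $\lambda$ under the unit circle of the $\C^*$-action.

\begin{lemma}\label{lem:Xo}
The following hold.
\begin{enumerate}
\item $\pi_1(X^\circ)=\Z\lambda\oplus(\Z/d)\delta$, and $\mu$ is a multiple of $\delta$.
\item $H_2(X^\circ)$ is generated by $\delta\times\lambda$ and $\tilde\rho$.
\item The image of $H_2(F)$ in $H_2(X^\circ)$ is generated by $\delta\times\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_\tau=(U\times\R)/\Z$ be the mapping torus of $\tau$. The space $(\LL^\times\times\R)/\Z$ is a principal $\C^*$-bundle over $U_\tau$. By Lemma~\ref{lem:open}, its projection to $X^\circ$ is a $\C^*$-equivariant map and a homotopy equivalence.

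By Lemma~\ref{lem:U} and the Wang sequence,
\[
\pi_1(U_\tau)=\Z,\qquad \pi_2(U_\tau)=H_2(U),\qquad H_2(U_\tau)=H_2(U)/\Z E=\Z\rho\oplus\Z\theta .
\]
The Euler class $e$ of the bundle satisfies $e(\rho)=0$ and $e(\theta)=d$. So $\pi_1(X^\circ)$ is a central extension of $\Z$ by $(\Z/d)\delta$. The loop $\lambda$ lifts to a path in $\LL^\times$ from a point to its image under $h$, whereas $\mu$ lifts to a loop. This proves (1).

In the Gysin sequence
\[
H_1(U_\tau)\to H_2(X^\circ)\to H_2(U_\tau)\xrightarrow{\ e\ }\Z ,
\]
the image of the first map is generated by $\delta\times\lambda$. The kernel of $e$ is generated by $\rho$, which is the image of $\tilde\rho$. This proves (2).

Let $E_\tau\subset U_\tau$ be the mapping torus of $\tau|_E$. Since $H_1(U,E)=0$, Lemma~\ref{lem:U}(3) and the relative Wang sequence give $H_2(U_\tau,E_\tau)=H_2(U,E)$. Thus $H_2(U_\tau)\to H_2(U_\tau,E_\tau)$ is the injection $H_2(U)/\Z E\to H_2(U,E)$. It follows that $H_2(E_\tau)\to H_2(U_\tau)$ is zero. Since $F$ corresponds to the part of the bundle over $E_\tau$, the Gysin sequence gives (3).
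\end{proof}

\subsection{The closed threefold}

Both $X^\circ$ and $X\setminus W$ are fiber bundles over $\Delta\setminus\{0\}$, so both deformation retract onto their common subset $X_D$. Hence Lemma~\ref{lem:Xo} also holds for $X_D$ and for $X\setminus W$. The regluing enters through the following relation.

\begin{lemma}\label{lem:mu}
In $H_1(X_\Delta)$, we have $\mu=\pm\lambda$.
\end{lemma}

\begin{proof}
The equations $z=w=1$ define a section of $X$ over $\Delta\setminus\{0,c\}$. It extends over $0$, because $V$ contains the open set $(\C^*)^2\times\C$ associated with the vertex $0$ of $\TT$. So $\mu$ is homologous to the restriction of this section to a small circle around $c$. In the piece glued in over $\Delta_c$, the section is $\kappa^{\pm1}$. As $s$ goes once around $c$, the logarithm of $\kappa$ increases by $\log\gamma_2$. So the small loop is homotopic in this piece to $\pm\lambda$.
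\end{proof}

\begin{lemma}\label{lem:X}
$X$ is simply connected, and the map $H_2(X\setminus W)\to H_2(X)$ is zero.
\end{lemma}

\begin{proof}
Since $W$ has real codimension $2$, the group $\pi_1(X)$ is a quotient of $\pi_1(X\setminus W)$. So it is abelian and generated by $\lambda$ and $\delta$. The orbit $\delta$ is null-homotopic in $X$, because the action has a fixed point. Hence $\mu=0$ by Lemma~\ref{lem:Xo}(1), and $\lambda=0$ by Lemma~\ref{lem:mu}. Thus $X$ is simply connected.

Since $\lambda$ is null-homologous in $X$ and $\C^*$ acts on all of $X$, the torus $\delta\times\lambda$ is null-homologous in $X$. By Lemma~\ref{lem:Xo}(3), the map $H_2(F)\to H_2(X)$ is zero.

It remains to consider $\tilde\rho$. It is swept out by $\mu$ under the circle acting on $z$, and this circle acts on $X_\Delta$. By Lemma~\ref{lem:mu}, $\tilde\rho$ is homologous up to sign to the torus swept out by $\lambda$ under the same circle. That torus lies in $F$, so it is null-homologous in $X$.
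\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) was proved in Section~\ref{sec:con}. By duality, $H_2(X,X\setminus W)\cong H^4(W)\cong\Z^d$. By Lemma~\ref{lem:X}, the sequence
\begin{equation}\label{eq:seq}
0\to H_2(X)\to\Z^d\to H_1(X\setminus W)\to0
\end{equation}
is exact. The first map is given by intersection with the $W_v$. The second sends the basis vector indexed by $v$ to the meridian $m_v$ of $W_v$.

The meridian $m_v$ is the loop $(z,w)=(s^{v_1},s^{v_2})$ over a small circle $|s|=\mathrm{const}$. So $v\mapsto m_v-m_0$ is a homomorphism on $\Z^2$, and it vanishes on $L$. Hence the second map of \eqref{eq:seq} factors through the surjection
\[
\Z^d\to\Z\oplus\Z^2/L,\qquad (n_v)\mapsto\Big(\sum n_v,\ \sum n_vv\Big).
\]
Both $\Z\oplus\Z^2/L$ and $H_1(X\setminus W)$ are isomorphic to $\Z\oplus\Z/d$, and a surjection between isomorphic finitely generated abelian groups is bijective. Therefore
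\[
H_2(X)=\Big\{(n_v)\in\Z^d\ \Big|\ \sum n_v=0,\quad \sum n_vv=0\text{ in }\Z^2/L\Big\}.
\]
This group is free of rank $d-1$. Its dual is $H_L$, where $\phi$ corresponds to the class $x_\phi=\sum_v\phi(v)[W_v]$.

Since $X$ is simply connected and $H_2(X)$ is free, all its cohomology groups are free. Its Euler characteristic is the number $2d$ of fixed points. So $2d=2+2(d-1)-b_3(X)$, and $b_3(X)=0$. Thus $H^{\mathrm{odd}}(X)=0$.

Consequently, $H^*_{S^1}(X;\Q)$ injects into the equivariant cohomology of the fixed point set. The equivariant first Chern class restricts to $\sum_vw_{\sigma,v}=0$ at each $\sigma$. Hence $c_1(X)=0$, which completes the proof of (2).

Near the fixed point $\sigma$, the invariant divisor $W_v$ is the union of the hyperplanes $z_{\sigma,v'}=0$ with $v'\equiv v\pmod L$. So $x_\phi$ has an equivariant lift that restricts to $\phi_\sigma$ at $\sigma$. The equivariant first Pontryagin class restricts to $\sum_vw_{\sigma,v}^2$. The localization theorem \cite{AB} now gives \eqref{eq:forms}.
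\end{proof}

\section{Types (P2) and (Q2)}\label{sec:p2}

\subsection{Two fixed points}

Let $L=\Z^2$, and let $\TT$ consist of the translates of the triangle with vertices $(0,0)$, $(1,0)$, $(0,1)$ and of its negative. The vector $\nu=(a,b)$ is admissible if $\gcd(a,b)=1$ and $ab(a+b)\neq0$. By Theorem~\ref{thm:main}, $X=X(\TT,L,\nu)$ has two fixed points, with weights
\[
\{a,b,-a-b\},\qquad\{-a,-b,a+b\}.
\]
Since $b_2(X)=0$, Theorem~\ref{thm:wall} shows that $X$ is diffeomorphic to $S^6$. This proves Theorem~\ref{thm:ex}(3). The vector field generating the action has exactly two zeros, both simple, so dimension $3$ occurs in Kosniowski's theorem.

\subsection{Realization}

Let $\widetilde X$ be the blow up of this threefold $X$ at a point or along a smooth rational curve, and let $x$ be the class of the exceptional divisor. Then $\widetilde X$ is simply connected, $H^{\mathrm{odd}}(\widetilde X)=0$ and $H^2(\widetilde X)=\Z x$. Blowing up preserves the Todd genus, so $\int c_1c_2=0$. In both cases $c_1$ is a non-zero multiple of $x$. Hence $\int c_2x=0$ and $\int p_1x=\int c_1^2x$.

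For the blow up at a fixed point, we get
\[
c_1=-2x,\qquad \int x^3=1,\qquad \int p_1x=4 .
\]
This realizes Type (P2).

Next, take the toric curve of $V$ associated with an edge of $\TT$. The two triangles adjacent to this edge are not translates of each other. So the curve projects to a smooth invariant rational curve $C\subset X$. Its normal bundle has degree $-2$, because $c_1(X)=0$. For the blow up along $C$, we get
\[
c_1=-x,\qquad \int x^3=2,\qquad \int p_1x=2 .
\]
This realizes Type (Q2). In both cases the $\C^*$-action lifts to $\widetilde X$.

\section{Type (P3)}\label{sec:p3}

\subsection{Weights and Chern classes}

Let $L=\Z\times2\Z$, and let $\TT$ consist of the $L$-translates of the four triangles in the table below. It is obtained from the triangulation of Section~\ref{sec:p2} by flipping the horizontal edges of even height.

Let $\nu=(a,b-a)$, where $a,b$ are non-zero coprime integers with $a+b$ odd. Then $\nu$ is admissible. Let $\phi$ be $1/2$ at the vertices of even height and $0$ at the others. This function is integral and generates $H_L$.
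\[
\begin{array}{c|c|c}
\text{vertices of }\sigma&\text{weights }w_{\sigma,v}&\phi_\sigma\\ \hline
(0,0),\ (1,-1),\ (0,1)&-a-b,\ a,\ b&-(a+b)/2\\
(1,0),\ (0,1),\ (1,-1)&a+b,\ -a,\ -b&(a+b)/2\\
(1,0),\ (0,1),\ (1,1)&a-b,\ -a,\ b&(a-b)/2\\
(0,0),\ (1,-1),\ (0,-1)&b-a,\ a,\ -b&(b-a)/2
\end{array}
\]
These are the weights of Type (P3) in \cite{JKMS}. For $x=x_\phi$, formula \eqref{eq:forms} gives
\[
\int x^3=\frac{(a+b)^2-(a-b)^2}{4ab}=1,\qquad
\int p_1x=\frac{2(a^2+ab+b^2)-2(a^2-ab+b^2)}{ab}=4 .
\]

\subsection{Realization}

The threefold $X(\TT,L,\nu)$ has these invariants and $c_1=0$, so it realizes Type (P3). By Theorem~\ref{thm:wall}, it is diffeomorphic to $\C P^3$. This proves Theorem~\ref{thm:ex}(2).

\section{Type (S)}\label{sec:s}

\subsection{Weights and Chern classes}

Let $L=\Z\times d\Z$, and let $(k_j)_{j\in\Z}$ be integers with $k_{j+d}=k_j$. Triangulate the strip $\R\times[j,j+1]$ by the horizontal translates of the two triangles
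\[
\{(0,j),\ (1,j),\ (k_j,j+1)\},\qquad\{(1,j),\ (k_j,j+1),\ (k_j+1,j+1)\}.
\]
For an admissible $\nu=(m,n)$, the weights at these two triangles are
\begin{equation}\label{eq:strip}
\pm\{n,\ m-k_jn,\ -m+(k_j-1)n\}.
\end{equation}

A function $\phi$ on $\Z^2/L$ depends only on the height $j$. Both triangles have $\phi_\sigma=n(\phi(j+1)-\phi(j))$ and the same sum of squares of weights, while their values of $e_\sigma$ are opposite. So their contributions to \eqref{eq:forms} cancel. Hence
\[
\int x_\phi^3=\int p_1x_\phi=0\qquad\text{for all }\phi .
\]

\subsection{Realization}

By Theorems~\ref{thm:main} and~\ref{thm:wall}, $X(\TT,L,\nu)$ is diffeomorphic to the connected sum of $d-1$ copies of $S^2\times S^4$. Blowing up a point adds a summand $\C P^3$. This proves Theorem~\ref{thm:ex}(1).

For $d=2$, the threefold realizes Type (S). More precisely, take $k_0=0$, $k_1=-k$ and an admissible $\nu=(a,-a-b)$. Then the weights \eqref{eq:strip} are
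\[
\pm\{a,\ b,\ -a-b\},\qquad \pm\{a-k(a+b),\ b+k(a+b),\ -a-b\},
\]
which are those of Type (S) with parameter $k$ in \cite{JKMS}. All six columns of Theorem~\ref{thm:types} are now realized, and the proof of Theorem~\ref{thm:int}(b) is complete.

\appendix

\section{Toric degenerations}\label{sec:app}

Mumford's construction \cite{Mu} assumes a polarization, which our tori do not have. Its analytic version needs none, and we include the proof. Let $V$ be the toric threefold of Section~\ref{sec:con}.

\begin{lemma}\label{lem:mumford}
Let $l\mapsto u_l$ be a homomorphism from $L$ to the group of holomorphic maps from a disc around $s=0$ to $(\C^*)^2$. Let $l\in L$ act on $(z,w)$ by multiplication by $(s^{l_1},s^{l_2})\,u_l(s)$. For small $\eta>0$, this extends to a free and properly discontinuous holomorphic action on $V_\eta=\{|s|<\eta\}$, and $s\colon V_\eta/L\to\{|s|<\eta\}$ is proper.
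\end{lemma}

\begin{proof}
Multiplication by $(s^{l_1},s^{l_2})$ is the toric automorphism induced by translating $\TT$ by $l$. Multiplication by $u_l(s)$ is given by the torus action. So the action extends to $V_\eta$.

For $0<|s|<1$, put
\[
\Log(z,w,s)=\frac{(\log|z|,\ \log|w|)}{\log|s|}\in\R^2 .
\]
Then
\begin{equation}\label{eq:bary}
b_{\sigma,v}\circ\Log=\frac{\log|z_{\sigma,v}|}{\log|s|}.
\end{equation}
The element $l$ translates $\Log$ by $l+\log|u_l(s)|/\log|s|$, which is linear in $l$. We choose $\eta<1$ so small that the second term has length at most $|l|/2$ for $0<|s|<\eta$.

A compact subset of $V_\eta$ lies in a finite union $\Omega$ of open sets of the form $\{|z_{\sigma,v}|<C\text{ for all }v\in\sigma\}\cap V_\eta$. By \eqref{eq:bary}, $\Log$ is bounded on $\Omega\cap\{s\ne0\}$. If the open set $l\Omega\cap\Omega$ is non-empty, it contains a point with $s\ne0$. Since $l$ moves $\Log$ by at least $|l|/2$, this happens for only finitely many $l$. So the action is properly discontinuous. It is free because $L$ is torsion-free.

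For $s\neq0$, the translation vectors form a lattice with a basis whose length is bounded independently of $s$. So every orbit with $s\ne0$ contains a point at which $\Log$ lies in one of finitely many fixed triangles $\sigma$. By \eqref{eq:bary}, this point lies in the closed unit polydisc of the chart of $\sigma$. Let $0<\eta'<\eta$, and intersect these finitely many polydiscs with $\{|s|\le\eta'\}$. Their image in $\{|s|\le\eta'\}/L$ is compact and contains the dense subset where $s\ne0$. It is therefore the whole space, which proves properness.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} L.~Alp\"oge, preprint announcing a complex structure on the six-sphere, 2026.

\bibitem{AB} M.~F.~Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.

\bibitem{Ca} E.~Calabi, \emph{Construction and properties of some $6$-dimensional almost complex manifolds}, Trans. Amer. Math. Soc. 87 (1958), 407--438.

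\bibitem{CDP} F.~Campana, J.-P.~Demailly and T.~Peternell, \emph{The algebraic dimension of compact complex threefolds with vanishing second Betti number}, Compositio Math. 112 (1998), 77--91, and 156 (2020), 679--696.

\bibitem{En} P.~Engel, preprint on complex structures on $S^6$, 2026.

\bibitem{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent. Math. 131 (1998), 25--83.

\bibitem{J} D.~Jang, \emph{Circle actions on almost complex manifolds with $4$ fixed points}, Math. Z. 294 (2020), 287--319.

\bibitem{JKMS} D.~Jang, S.~Kuroki, M.~Masuda and T.~Sato, \emph{Six-dimensional GKM manifolds with four fixed points}, arXiv:2602.16225.

\bibitem{Ju} P.~E.~Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge Philos. Soc. 73 (1973), 293--300.

\bibitem{Kod} K.~Kodaira, \emph{On compact analytic surfaces II}, Ann. of Math. 77 (1963), 563--626.

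\bibitem{Ko} C.~Kosniowski, \emph{Holomorphic vector fields with simple isolated zeros}, Math. Ann. 208 (1974), 171--173.

\bibitem{Mu} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972), 239--272.

\bibitem{Sh} T.~Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990), 211--240.

\bibitem{Si} J.~H.~Silverman, \emph{Computing heights on elliptic curves}, Math. Comp. 51 (1988), 339--358.

\bibitem{Wa} C.~T.~C.~Wall, \emph{Classification problems in differential topology V. On certain $6$-manifolds}, Invent. Math. 1 (1966), 355--374.

\end{thebibliography}

\end{document}
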